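\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\font\russ=wncyr10 scaled 1100
\def\sha{\hbox{\russ\char88}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\length}{length}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
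\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\rgamma}{\mathsf{R}\Gamma}
\newcommand{\idet}{{\det}^{-1}}

\begin{document}

\title[An integral Mazur--Tate formula]{An integral Mazur--Tate formula:\\ torsion primes and generalized regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mazur--Tate Conjecture is formulated after inverting the order of the rational torsion subgroup, and its prediction of the order of vanishing fails otherwise. We prove a version that holds at every prime, including the divisors of the torsion order, and we lift it from a congruence to an identity in the group ring. The result is exact in analytic rank at most one. In higher rank one $p$-adic constant remains undetermined.
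\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discussion of the main results}
Fix an elliptic curve $E$ over $\QQ$, of conductor $N$, Mordell--Weil rank $r$ and torsion order $\tau$. For each natural number $M$, the modular symbols of $E$ define an element $\theta_M$ of the rational group ring of $G_M:=(\ZZ/M)^\times/\{\pm1\}$. We call $M$ \emph{admissible} if $E$ has split multiplicative reduction at every prime whose square divides $M$. We write $r_M$ for $r$ plus the number of split multiplicative primes that divide $M$.

For admissible $M$, Mazur and Tate \cite[Conj.~4]{MT} conjectured that $\theta_M$ lies in the $r_M$-th power of the augmentation ideal. They also conjectured that, once $\tau$ is inverted, its class modulo the next power is $\#\sha$ times a regulator. Here $\sha$ is the Tate--Shafarevich group of $E$.

The order of vanishing was studied by Ota \cite{ota} and by Bullach and Honnor \cite{BH}, in both cases at primes $p>3$ for which the Galois image is large. For the leading term, Burns, Kurihara and Sano \cite[Th.~1.1]{BKS} deduced the conjecture from the Birch and Swinnerton-Dyer Conjecture together with their Generalized Perrin-Riou Conjecture. They require $M$ to be square-free and prime to $N$. They also require each relevant prime $p$ to have surjective mod $p$ representation and not to divide $6MN$, the Tamagawa numbers, or the numbers of non-singular points modulo the primes dividing $pMN$. For semistable curves of analytic rank one and supersingular such $p$, they obtain the formula unconditionally up to a unit \cite[Cor.~1.2]{BKS}.

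The conjecture itself leaves two questions open. Firstly, it gives no leading term at the primes dividing $\tau$, and Llerena-C\'ordova \cite{LC} has found examples in which even the predicted order of vanishing is wrong there. Secondly, the regulator is often zero. For this reason Bertolini and Darmon \cite{BD} proposed a finer `generalized regulator' that lies in the group ring itself. In this article we answer both questions for curves of analytic rank at most one, with no hypothesis on the prime, the Galois image or the reduction of $E$.

Let $p$ be any prime, $G$ the maximal $p$-quotient of $G_M$ and $I$ the augmentation ideal of $\ZZ_p[G]$. We use a regularization $\theta_M^*$ of $\theta_M$, from which $\theta_M$ is recovered by M\"obius inversion (see \S\ref{s:mod}). For a square-free natural number $t$ prime to $pMN$ we set
\[
\theta_{M,t}:=\theta_M^*\cdot\prod_{\ell\mid t}(\ell\sigma_\ell^{-1}-a_\ell+\sigma_\ell)\in\QQ_p[G].
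\]
This imitates the way in which Gross \cite{gross} removes roots of unity from his refined class number formula. The Mazur--Tate pairing is defined on two extended Mordell--Weil groups $A_{M,t}$ and $B_M$ of rank $r_M$ (see \S\ref{s:pair}).

\begin{hypothesis}\label{hyp}
$M$ is admissible, and neither $A_{M,t}$ nor $B_M$ has an element of order $p$.
\end{hypothesis}

For admissible $M$ this holds if $p\nmid\tau$. It holds for every $p$ if $t>1$ and $M$ has a prime factor $\ell\ne p$ that is not split multiplicative. Adding such a factor to $M$ only multiplies $\theta^*_M$ by a non-zero-divisor, so no admissible layer is lost.

Under Hypothesis \ref{hyp} the pairing has a regulator $\Reg_{M,t}\in I^{r_M}/I^{r_M+1}$. If $\sha[p^\infty]$ is finite, we also define a generalized regulator $\cR_{M,t}\in\ZZ_p[G]$, unique up to a factor in $1+I$ (Definition \ref{d:reg}). It generates the Fitting ideal of a Selmer module, and it lifts $\#\sha[p^\infty]\cdot\Reg_{M,t}$.

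\begin{theorem}\label{main}
Let $E$ be any elliptic curve over $\QQ$, and $p$ any prime for which $\sha[p^\infty]$ is finite. There is a constant $c_p\in\ZZ_p$, depending only on $E$ and $p$, such that the following claims hold for all $M$ and $t$ that satisfy Hypothesis \ref{hyp}.
\begin{itemize}
\item[(i)] $\theta_{M,t}$ belongs to $I^{r_M}$, and $\theta_{M,t}\equiv c_p\Reg_{M,t}$ modulo $I^{r_M+1}$.
\item[(ii)] $\theta_{M,t}=x\cdot\cR_{M,t}$ for an element $x$ of $\ZZ_p[G]$ of augmentation $c_p/\#\sha[p^\infty]$.
\item[(iii)] If $\ord_{s=1}L(E,s)\le1$, then $c_p$ is the analytic order of $\sha$:
\[
c_p=\sha_{\rm an}:=\frac{L^{(r)}(E,1)\cdot\tau^2}{\Omega\cdot\Reg^{\rm NT}\cdot\Tam(E)}.
\]
\end{itemize}
\end{theorem}

In case (iii) the finiteness of $\sha$ is a theorem of Gross--Zagier and Kolyvagin, so the result is unconditional. The equality $\sha_{\rm an}=\#\sha$ is known in many such cases (see, for example, \cite{BSTW}), and a proof in all of them is given in the preprint \cite[Th.~1.1]{OAI}. That equality is used only in the next result.

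\begin{corollary}\label{cor1}
Suppose that $\ord_{s=1}L(E,s)\le1$ and $\sha_{\rm an}=\#\sha$. For every prime $p$, and all $M$ and $t$ as in Hypothesis \ref{hyp}, one has
\[
\theta_{M,t}\equiv\#\sha\cdot\Reg_{M,t}\pmod{I^{r_M+1}}\quad\text{and}\quad
\theta_{M,t}\in(1+I)\cdot\frac{\#\sha}{\#\sha[p^\infty]}\cdot\cR_{M,t}.
\]
In particular, the Mazur--Tate Conjecture with $\tau$ inverted holds at every admissible layer.
\end{corollary}

The theorem also explains what goes wrong when $\tau$ is not inverted. At a character of order $p$, a rational point of order $p$ can lower the order of vanishing by two, and the unexpected coefficient is again a regulator.

\begin{corollary}\label{cor2}
Let $p$ be odd, with $E(\QQ)[p]\ne0$ and $\sha[p^\infty]$ finite. Let $M$ be a product of powers of split multiplicative primes, $\chi$ a character of $G_M$ of order $p$, and $\pi$ a uniformizer of $\ZZ_p[\chi]$. Choose distinct primes $t,t'\nmid pMN$ that are not $1$ modulo $p$ and satisfy $\chi(t),\chi(t')\ne1$. Then
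\[
\chi(\theta_M)\equiv-\frac{c_p\cdot\chi(\Reg_{Mt',t})}{(t-1)(t'-1)(\chi(t)-1)(\chi(t')-1)}\pmod{\pi^{r_M-1}}.
\]
Hence $\ord_\pi\chi(\theta_M)\ge r_M-2$, with equality exactly when $c_p\,\chi(\Reg_{Mt',t})\not\equiv0$ modulo $\pi^{r_M+1}$.
\end{corollary}

Equality does occur (Example \ref{ex}).

One would most like to prove $c_p=\#\sha$ in every rank. We have not been able to do this for any curve with $r\ge2$. For such curves Theorem \ref{main} reduces the conjecture, at all layers and in its integral form, to that one equality for each $p$.

The proof has three steps. In \S\ref{s:zeta} we show that Kato's zeta element comes from the determinant of Galois cohomology, for every $p$. In \S\ref{s:proof} we deduce that $\theta_{M,t}$ is a multiple of $\cR_{M,t}$, and we show that the augmentation of the multiplier can be read off from a sequence of layers of prime conductor. In \S\ref{s:gz} we compute it along that sequence by means of a tame Gross--Zagier formula.

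The use of determinantal zeta elements and Bockstein maps follows \cite{BKS}. For $p>3$ and large image, results like that of \S\ref{s:zeta} are due to Bullach and Burns \cite{BB}; see also \cite{HR}. Selmer complexes for split multiplicative primes appear in \cite{BH}, and Castella and Sano \cite{CS} treat an analogue for Heegner points. We replace Kolyvagin systems by patching in the manner of Taylor and Wiles. Limits over auxiliary tame characters are also used in \cite{OAI} to prove integrality of a determinant of Kato's element, whose valuation is there computed by a tame height formula. Our \S\ref{s:gz} is modelled on Perrin-Riou's $p$-adic Gross--Zagier formula \cite{PR}, with the Rankin--Selberg method replaced by a count of geodesics in the spirit of Jacquet's relative trace formula \cite{jacquet}.

\subsection{General notation}
We write $T$ for the $p$-adic Tate module of $E$ and put $V:=\QQ_p\otimes T$. We fix a N\'eron differential $\omega$ and put $\Omega:=\int_{E(\RR)}|\omega|$. The identity component of the N\'eron model is $\mathcal E^0$. We set $\mathrm{Tam}_\ell:=[E(\QQ_\ell):E_0(\QQ_\ell)]$ and $\Tam(E):=\prod_\ell\mathrm{Tam}_\ell$, and we write $\sq_\ell$ for the Tate period at a split multiplicative prime. For a number field $F$ we put $F_v:=F\otimes\QQ_v$. Embeddings of $\overline\QQ$ into $\CC$ and $\overline\QQ_p$ are fixed.

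On a group ring, $\aug$ is the augmentation and $\#$ is the involution $\sigma\mapsto\sigma^{-1}$. For a prime $\ell$ that is unramified in the field under discussion, we set
\[
e_\ell:=\ell\sigma_\ell-a_\ell+\mathbf 1_N(\ell)\sigma_\ell^{-1},
\]
where $\mathbf 1_N$ is the trivial character modulo $N$. Then $\aug(e_\ell)=\#\mathcal E^0(\FF_\ell)$. Also $\chi(e_\ell)$ is $\ell\chi(\ell)$ times the inverse of the Euler factor of $L(E,\bar\chi,1)$ at $\ell$, so $e_\ell$ is a non-zero-divisor. Dirichlet characters are taken to be primitive, and $\fg(\chi)$ is the Gauss sum.

\section{Review of the Mazur--Tate Conjecture}

\subsection{Modular elements}\label{s:mod}
Let $f=\sum a_ne^{2\pi inz}$ be the newform of $E$, and set
\[
\lambda(x):=2\pi\int_0^\infty f(x+iy)\,dy,\qquad
\theta_M:=\Omega^{-1}\sum_{a\in(\ZZ/M)^\times}\lambda(a/M)\,\sigma_a\in\QQ[G_M].
\]
The denominators of the $\theta_M$ are bounded, by the Manin--Drinfeld theorem. We recall the following facts from \cite[Ch.~I]{MT}. If $\chi$ has conductor $M$, then $\chi(\theta_M)=\fg(\chi)L(E,\bar\chi,1)/\Omega$. The projection of $\theta_{M\ell}$ to $\QQ[G_M]$ is $(a_\ell-\sigma_\ell-\mathbf 1_N(\ell)\sigma_\ell^{-1})\theta_M$ if $\ell\nmid M$. It is $\theta_M$ if $\ell$ divides $M$ and is split multiplicative.

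Let $M$ be admissible. Divide the set $S$ of its prime factors into the set $S_m$ of split multiplicative primes and the complement $S_0$, and put $M_0:=\prod_{\ell\in S_0}\ell$. For $d\mid M_0$, define $\nu_d:\QQ[G_{M/d}]\to\QQ[G_M]$ by choosing a lift and multiplying it by $\prod_{\ell\mid d}N_\ell$. Here $N_\ell$ is the sum of the $\sigma_a$ for $a\in(\ZZ/\ell)^\times\subset(\ZZ/M)^\times$. We set
\begin{equation}\label{e:reg}
\theta_M^*:=\sum_{d\mid M_0}\mu(M_0/d)\,\nu_d(\sigma_d\theta_{M/d}).
\end{equation}
By M\"obius inversion, the same formula holds with $\theta$ and $\theta^*$ interchanged. For $\ell\nmid M$, the facts above give
\begin{equation}\label{e:norm}
\theta^*_{M\ell}\longmapsto
\begin{cases}(1-\sigma_\ell)\,\theta_M^*&\text{if $\ell$ is split multiplicative,}\\ e_\ell\,\theta_M^*&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The pairing and its regulator}\label{s:pair}
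Let $\widetilde A_M$ be the group of pairs $(P,(u_\ell)_{\ell\in S_m})$, where $P\in E(\QQ)$ and $u_\ell\in\QQ_\ell^\times$ is a Tate parameter of $P$. It contains each period $\sq_\ell$. We define two subgroups of finite index:
\begin{itemize}
\item $A=A_{M,t}$, by the conditions $P\in E_1(\QQ_\ell)$ for $\ell\mid t$;
\item $B=B_M$, by the conditions $P\in E_1(\QQ_\ell)$ for $\ell\in S_0$ and $P\in E_0(\QQ_\ell)$ for $\ell\notin S$.
\end{itemize}
Each is the kernel of a map from $\widetilde A_M$ to a product of groups $E(\QQ_\ell)/E_i(\QQ_\ell)$. We write $j_A$ and $j_B$ for the orders of the two cokernels.

For $P\in E(\QQ)$, let $W_P$ be the extension of $E$ by $\GG_m$ obtained by removing the zero section from $\cO((P)-(0))$. It extends canonically to an extension $\cW_P$ of $\mathcal E^0$ by $\GG_m$. Let $a=(P,(u_\ell))\in\widetilde A_M$. For $\ell\in S_m$, theta functions identify $W_P$ over $\QQ_\ell$ with $\GG_m^2/(u_\ell,\sq_\ell)^\ZZ$, so that $s_\ell(v):=(1,v)$ lifts the Tate parametrization.

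Given $b=(Q,(v_\ell))\in B$, choose a lift $\widetilde Q\in W_P(\QQ)$ of $Q$, and local lifts $Q_\ell$ as follows. For $\ell\notin S$ take $Q_\ell$ in $\cW_P(\ZZ_\ell)$. For $\ell\in S_0$ take it in the kernel of reduction. For $\ell\in S_m$ take $Q_\ell=s_\ell(v_\ell)$. The Mazur--Tate pairing \cite[Ch.~II]{MT} is
\[
\langle a,b\rangle:=\rho\bigl((\widetilde Q/Q_\ell)_\ell\bigr)\in G_M,
\]
where $\rho$ is the map on finite ideles that kills $\QQ^\times$ and sends $u\in\widehat\ZZ^\times$ to $\sigma_u$. This fixes our signs. Note that $\rho$ sends a uniformizer at $\ell\nmid M$ to $\sigma_\ell^{-1}$, and that $\langle a,\sq_\ell\rangle=\rho(u_\ell)$ for $\ell\in S_m$.

Let $\mathbf a$ and $\mathbf b$ be the exterior products of bases of $A$ and $B$ modulo torsion, chosen to have the same orientation. Define $\widetilde{\mathbf a}$ in the same way for $\widetilde A_M$. Comparing indices gives
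\begin{equation}\label{e:eta}
\eta_{M,t}:=\frac{j_A\,j_B}{\#A_{\rm tors}\,\#B_{\rm tors}}\,\mathbf b\otimes\mathbf a
=\prod_{\ell\mid M_0t}\#\mathcal E^0(\FF_\ell)\prod_{\ell\notin S_m}\mathrm{Tam}_\ell\cdot\frac{\widetilde{\mathbf a}\otimes\widetilde{\mathbf a}}{(\#\widetilde A_{M,\rm tors})^2}.
\end{equation}
Under Hypothesis \ref{hyp} the first coefficient lies in $\ZZ_p$. We identify $G$ with $I/I^2$ and define
\[
\Reg_{M,t}:=\frac{j_A\,j_B}{\#A_{\rm tors}\,\#B_{\rm tors}}\det(\langle a_i,b_j\rangle)\in I^{r_M}/I^{r_M+1},
\]
where $(a_i)$ and $(b_j)$ are the chosen bases.

\begin{remark}\label{r:MT}
Let $p\nmid\tau$. By the inverse of (\ref{e:reg}), Theorem \ref{main}(i) with $t=1$ gives $\theta_M\in I^{r_M}$ and
\[
\theta_M\equiv c_p\sum_{d\mid M_0}\mu(M_0/d)\,\nu_d(\Reg_{M/d,1})\pmod{I^{r_M+1}}.
\]
The sum is the corrected discriminant of \cite[(2.6)]{MT}. Passing from $G_M$ to $G$ loses nothing, since the complementary factor of $\ZZ_p[G_M]$ lies in every power of the augmentation ideal. With $c_p=\#\sha$, this is therefore the $p$-part of \cite[Conj.~4]{MT} (compare \cite[Conj.~2.4]{ota}).
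\end{remark}

\section{Selmer complexes and generalized regulators}\label{s:sel}

We assume Hypothesis \ref{hyp} and that $\sha[p^\infty]$ is finite. In this section $G$ may be any quotient of $G_M$ of $p$-power order. Let $F$ be the corresponding field and $R:=\ZZ_p[G]$. Let $\Sigma$ be a finite set of primes that contains the divisors of $pMNt$.

We let $\sigma\in G$ act on points and cohomology over $F$ \emph{through $\sigma^{-1}$}. Thus cohomology of $T$ over $F$ is cohomology of $T\otimes R$ over $\QQ$, with Galois acting on $R$ through its map to $G$.

\subsection{Local conditions}
Fix $a=(P,(u_\ell))\in A$. Let $W$ be one of $\GG_m$, $W_P$, $E$, with respective model $\cW=\GG_m$, $\cW_P$, $\mathcal E^0$ and Tate module $T(W)$. For $v\in\Sigma\cup\{\infty\}$ we define a local condition $Y_v(W)\to\rgamma(F_v,T(W))$.
\begin{itemize}
\item Suppose that $v\notin S_m$ and $v\nmid t$. Let $U$ be $W(F_v)$ if $v=\infty$. Otherwise let $U$ be $\cW(\cO_{F,v})$ if $v\notin S$, and its kernel of reduction if $v\in S_0$. Put $Y_v(W):=U^\wedge[-1]$, where $\wedge$ is derived $p$-completion. The map is the completion of $U\to\rgamma(F_v,W)$.
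\item If $v\in S_m$, put $Y_v(\GG_m):=0$ and $Y_v(W_P)=Y_v(E):=\rgamma(F_v,\ZZ_p(1))$. The maps come from $s_v$ and from the Tate parametrization.
\item If $v\mid t$, put $Y_v(\GG_m):=0$ and $Y_v(W_P)=Y_v(E):=\rgamma(F_v,T)$. Here we use the unique splitting of $T(W_P)\to T$ over $\QQ_v$. It exists because $P$ lies in the $p$-divisible group $E_1(\QQ_v)$.
\end{itemize}
The associated Selmer complexes lie in exact triangles
\begin{equation}\label{e:tri}
\rgamma_c(\cO_{F,\Sigma},T(W))\to D_F(W)\to{\bigoplus}_vY_v(W).
\end{equation}
For each $v$, the three local conditions form a short exact sequence of complexes. We therefore also have a triangle
\begin{equation}\label{e:triW}
D_F(\GG_m)\to D_F(W_P)\to D_F(E).
\end{equation}

All terms of (\ref{e:tri}) are perfect over $R$ and commute with descent to subfields of $F$. For Galois cohomology this is standard, including when $p=2$ \cite{flach}. At $\infty$ the module $U$ is induced, as $F$ is real. For $v\in S_0\setminus\{p\}$ one has $U^\wedge=0$. In the other cases $F$ is unramified at $v$, so $U$ is cohomologically trivial by Lang's theorem. We abbreviate $D_F(E)$ to $D_F$ and $Y_v(E)$ to $Y_v$. The complex $D_F$ does not depend on $\Sigma$.

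\begin{proposition}\label{p:sel}
The following claims are valid.
\begin{itemize}
\item[(i)] $H^1(D_\QQ)=B\otimes\ZZ_p$, and the order of $H^2(D_\QQ)_{\rm tors}$ is the $p$-part of $\#\sha[p^\infty]\,j_Aj_B$.
\item[(ii)] There is an isomorphism $a\mapsto\delta_a$ from $A\otimes\ZZ_p$ to $\Hom(H^2(D_\QQ),\ZZ_p)$.
\item[(iii)] $D_F$ is represented by a complex $R^d\xrightarrow{\bA}R^d$ in degrees one and two.
\item[(iv)] The Bockstein map $\beta:H^1(D_\QQ)\to H^2(D_\QQ)\otimes I/I^2$ of $D_F$ satisfies $\delta_a(\beta(b))=\langle a,b\rangle$.
\end{itemize}
\end{proposition}

\begin{proof}
The complex $D_\QQ[1]$ is the completion of a complex $\mathcal D$ formed in the same way from $\rgamma(\ZZ[1/\Sigma],E)$. Its local conditions are $U$, $\rgamma(\QQ_v,\GG_m)$ and $\rgamma(\QQ_v,E)$ in the three cases above. One has $H^0(\mathcal D)=B$. By Hilbert's Theorem 90, $H^1(\mathcal D)$ is an extension of the group of $E$-torsors that are locally trivial outside $t$ by a group of order $j_B$. By the Cassels--Tate exact sequence \cite[I.6]{milne}, the $p$-primary part of this group of torsors has order the $p$-part of $\#\sha[p^\infty]\,j_A$. This proves (i).

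The top cohomology group of $D_\QQ(\GG_m)$ is $H^3=\ZZ_p$. So (\ref{e:triW}) gives a morphism $\delta_a:D_\QQ\to\ZZ_p[-2]$, which is additive in $a$. Let $\mathcal M$ be the group of all morphisms $D_\QQ\to\ZZ_p[-2]$. Dualizing (\ref{e:tri}) by Poitou--Tate duality gives an exact sequence
\[
0\to{\bigoplus}_{\ell\in S_m}\ZZ_p\cdot\mathrm{inv}_\ell\to\mathcal M\to H^1(\ZZ[1/\Sigma],T).
\]
The image of the last map consists of the classes that are finite at $p$ and vanish at the primes dividing $t$. As $\sha[p^\infty]$ is finite, this image is $(A/\langle\sq_\ell\rangle_{\ell\in S_m})\otimes\ZZ_p$.

Now $\delta_a$ maps to the class of the extension $T(W_P)$, which up to sign is the Kummer class of $P$. If $a=\sq_\ell$, then $W_P=\GG_m\times E$ and the first component of $s_\ell$ is $v\mapsto v^{-1}$, so $\delta_a=\pm\mathrm{inv}_\ell$. Hence $\delta$ is an isomorphism $A\otimes\ZZ_p\simeq\mathcal M$.

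By (\ref{e:tri}), $H^3(D_\QQ)$ is finite and there is no higher cohomology. The dual of $H^3(D_\QQ)$ is the torsion subgroup of $\mathcal M$, which vanishes by Hypothesis \ref{hyp}. This proves (ii). It also shows that $D_\QQ$ has cohomology only in degrees one and two, of equal rank, with $H^1$ torsion-free. Nakayama's lemma now gives (iii).

The connecting map $H^1(D_\QQ)\to H^2(D_\QQ(\GG_m))$ sends $b$ to the image of $(\widetilde Q/Q_v)_v$, where $Q_v$ is a lift that satisfies the local condition at $v$. For $v\mid t$ this lift is torsion, hence integral. So these lifts are the ones used in \S\ref{s:pair}. On $H^1(\QQ_v,\ZZ_p(1))$, the Bockstein map of $D_F(\GG_m)$ is cup product with $G_{\QQ_v}\to G$, which is the local reciprocity map. Since (\ref{e:triW}) is $R$-linear, (iv) follows up to a universal sign. We absorb that sign into $\delta$.
\end{proof}

\subsection{The generalized regulator}
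An element $\fx$ of $\idet_RD_F=\bigwedge^dR^d\otimes(\bigwedge^dR^d)^*$ has two invariants. The first is its image $\Delta(\fx)\in R$ under $\bigwedge^d\bA$. The second comes from its image in
\[
\idet_{\ZZ_p}D_\QQ=\#H^2(D_\QQ)_{\rm tors}\cdot{\bigwedge}^{r_M}(B\otimes\ZZ_p)\otimes{\bigwedge}^{r_M}(A\otimes\ZZ_p).
\]
We write this image as $u(\fx)\cdot\eta_{M,t}$. By Proposition \ref{p:sel}(i), the image of $u$ is $\#\sha[p^\infty]\,\ZZ_p$.

\begin{definition}\label{d:reg}
We set $\cR_{M,t}:=\Delta(\fx_0)$, where $\fx_0$ is a basis of $\idet_RD_F$ with $u(\fx_0)=\#\sha[p^\infty]$. This element is unique up to $1+I$ and generates the Fitting ideal of $H^2(D_F)$.
\end{definition}

\begin{lemma}\label{l:lead}
The following claims are valid.
\begin{itemize}
\item[(i)] $\Delta(\fx)\in I^{r_M}$ and $\Delta(\fx)\equiv u(\fx)\Reg_{M,t}$ modulo $I^{r_M+1}$.
\item[(ii)] Let $q\nmid pMNt$ be a prime, and let $D'_F$ be the complex for $(Mq,t)$ over the same field $F$. For each $\fx'\in\idet_RD_F'$ there is $\fx\in\idet_RD_F$ with $\Delta(\fx')=e_q\Delta(\fx)$ and $u(\fx')=u(\fx)$.
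\end{itemize}
\end{lemma}

\begin{proof}
Choose bases so that $\aug(\bA)={\rm diag}(0,\bA')$, where the zero block has columns indexed by the $b_j$ and rows indexed by the $\delta_{a_i}$. Modulo $I^2$, the corresponding block of $\bA$ is $(\langle a_i,b_j\rangle)$. Hence $\det\bA\equiv\det\bA'\cdot\det(\langle a_i,b_j\rangle)$ modulo $I^{r_M+1}$. This is (i).

The cone of $D_F'\to D_F$ is $\rgamma(\FF_q,T\otimes R)$. It is given by a $2\times2$ matrix whose determinant we may take to be $e_q$. So $D'_F$ is given by a block triangular matrix whose diagonal blocks are this matrix and $\bA$. Under the resulting identification of determinants, $\Delta$ is multiplied by $e_q$ and the image over $\QQ$ is multiplied by $\#E(\FF_q)$. Since $\eta_{Mq,t}=\#E(\FF_q)\,\eta_{M,t}$ by (\ref{e:eta}), claim (ii) follows.
\end{proof}

\section{Determinantal zeta elements}\label{s:zeta}

In this section $F$ is any real abelian $p$-extension of $\QQ$, and $\Sigma$ contains the primes that divide $pN$ or ramify in $F$. Let $F_\infty=\bigcup F_n$ be the cyclotomic $\ZZ_p$-extension and $\Lambda:=\ZZ_p[[\Gal(F_\infty/\QQ)]]$. This is a local Cohen--Macaulay ring of dimension two. Its only height one prime that contains $p$ is the kernel $\fP_0$ of $\Lambda\to\overline\Lambda:=\FF_p[[\Gal(\QQ_\infty/\QQ)]]$. We write $G_\Sigma$ for the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma\cup\{\infty\}$.

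Let $C$ be the Selmer complex of $T\otimes\Lambda$ with local condition $0$ at each prime of $\Sigma$ and $Y_\infty$ at infinity. It is perfect, of amplitude $[1,3]$, and $H^3(C)$ is dual to the finite group $E(F_\infty)[p^\infty]$. At a prime $\fP$ of height at most one it therefore has the form $\Lambda_\fP^d\xrightarrow{\bA}\Lambda_\fP^{d+1}$.

Put $\HH^i:=\varprojlim H^i(\cO_{F_n,\Sigma},T)$, with its \emph{natural} Galois action. By Poitou--Tate duality, the transpose of $\bA$ has kernel $\HH^1_\fP$. If $p\notin\fP$, its cokernel is $\HH^2_\fP$. The functional $y\mapsto\det(y\,|\,\bA)$ defines a canonical map
\[
\Pi:\idet_{\Lambda_\fP}C_\fP\to\HH^1_\fP.
\]

\subsection{Kato's zeta elements}
We use the following results of Kato \cite{kato}. We write $\HH^2_{\rm loc}$ for $\varprojlim H^2(F_{n,p},T)$.
\begin{itemize}
\item[(K1)] $\HH^2$ is torsion. The module $\HH^1$ is torsion-free, $\HH^1[1/p]$ is free of rank one, and its elements are determined by their dual exponentials. The same holds over imaginary abelian fields.
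\item[(K2)] There is $z\in\HH^1[1/p]$ with $\sum_\sigma\chi(\sigma)\,\sigma\exp^*_\omega(z)=L_\Sigma(E,\chi,1)/\Omega$ for all $\chi$ of finite order.
\item[(K3)] If $\fP\ne\fP_0$ has height one, then $\length\HH^2_\fP\le\length(\HH^1_\fP/\Lambda_\fP z)+\length\HH^2_{{\rm loc},\fP}$.
\item[(K4)] There is a lattice $L\subset H^1(E(\CC),\QQ)$, with $T_0:=L\otimes\ZZ_p(1)\subset V$ stable under Galois, that has the following property. Let $\gamma\in L$, let $m$ have all its prime factors in $\Sigma$, and let $c>1$ be congruent to $1$ modulo $N$ and prime to $6$ and $\Sigma$. Then there is $y\in\varprojlim_nH^1(\ZZ[1/\Sigma,\zeta_{mp^n}],T_0)$ such that, for every $\chi$ and with $\pm=\chi(-1)$,
\[
\sum_\sigma\chi(\sigma)\,\sigma\exp_\omega^*(y)\cdot[\omega]^\pm=c^2(c-\bar\chi(c))^2L_\Sigma(E,\chi,1)\cdot\gamma^\pm.
\]
\end{itemize}

Claims (K1)--(K3) are \cite[Th.~12.4 and 12.5]{kato} for the twists of $f$ by Dirichlet characters. Two adjustments are involved. Passing from Kato's cohomology groups and zeta elements to the $\Sigma$-imprimitive ones changes both sides of (K3) by the same Euler factors. Normalizing the period of each twist multiplies its zeta element by a non-zero constant.

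In (K4), $[\omega]$ is the class of $\omega$ in $H^1(E(\CC),\CC)$, and $L$ is the image of $H^1(Y_1(N)(\CC),\ZZ)$. This lattice is generated by the classes $\delta(f,1,\xi)$ with $\xi\in{\rm SL}_2(\ZZ)$ \cite[Th.~13.6]{kato}. The elements $y$ are those of \cite[(8.1.3)]{kato} with $d=c$, and the formula combines Theorems 6.6 and 9.7 there. Clearly (K4) remains true if $L$ is rescaled.

\begin{lemma}\label{l:int}
One has $z\in\HH^1_{\fP_0}$. If $E[p]$ is irreducible, then $(c-\sigma_c)^2z\in\HH^1$ for every $c$ as in {\rm(K4)}.
\end{lemma}

\begin{proof}
Write $T^-$ for the submodule on which complex conjugation acts as $-1$, and rescale $L$ so that $T_0^-=T^-$. By linearity we may then apply (K4) to the generator $\gamma$ of $H^1(E(\CC),\ZZ)^+$ for which $[\omega]^+=\frac12\Omega\gamma$. Put $s:=c^2(c-\sigma_c)^2$. This element does not lie in $\fP_0$.

If $p$ is odd, the corestriction of $y$ to $F_\infty$ is $2sz$. If $p=2$, then (K1) shows that the corestriction of $y$ to $F_\infty(i)$ is the restriction of $sz$. Restriction identifies integral classes over $F_\infty$ with invariant integral classes over $F_\infty(i)$, because Iwasawa cohomology vanishes in degree zero. In both cases, therefore, $sz\in\HH^1(T_0)$. If $E[p]$ is irreducible then $T_0=T$, and we are done.

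It remains to show that $\HH^1(T')_{\fP_0}$ is the same for all stable lattices $T'$ with $T'^-=T^-$. These lattices form a connected part of the Bruhat--Tits tree, and of two adjacent ones, one has index $p$ in the other. So let $T'\subset T''$ be such a pair. The quotient $T''/T'$ is given by an even character $\phi$.

Let $\bar x$ be the image of a class $x\in\HH^1(T'')$ in $H^1(G_\Sigma,\phi\otimes\Lambda)$. It vanishes at $\infty$, since a cocycle sends complex conjugation into $T''^-\otimes\Lambda=T'^-\otimes\Lambda$. Let $F'_\infty$ be the real abelian field generated by $F_\infty$ and the field cut out by $\phi$. The restriction of $\bar x$ to $F'_\infty$ factors through the Galois group of the maximal totally real abelian pro-$p$ extension unramified outside $\Sigma$. That group is finitely generated over $\ZZ_p$, by the Ferrero--Washington theorem \cite{FW} and Kummer theory. The restriction thus has finite image.

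Take $g_0\in\Gal(F'_\infty/\QQ)$ of infinite order with $\phi(g_0)=1$. It preserves this finite image, and no $g_0^k-1$ with $k\ge1$ is a zero-divisor on $\Lambda/p$. Hence the restriction is zero. By Sah's lemma $(g_0-1)\bar x=0$, that is, $(g_0-1)x\in\HH^1(T')$. As $g_0-1\notin\fP_0$, this proves the claim.
\end{proof}

\subsection{Integrality of the determinantal element}

\begin{theorem}\label{t:det}
There is an element $\fz$ of $\idet_\Lambda C$ with $\Pi(\fz)=z$.
\end{theorem}

\begin{proof}
Let $\fb$ be a basis of $\idet_\Lambda C$. By (K1) one has $z=u\cdot\Pi(\fb)$ for a unique $u$ in the total quotient ring of $\Lambda$. We must show that $u\in\Lambda$, and this may be checked at the primes of height one. Adding a prime $q$ to $\Sigma$ multiplies both $z$ and $\Pi(\fb)$ by $e_q$, up to units. So it changes $u$ only by a unit.

\smallskip
\emph{Step 1: preparations at $\fP_0$.} Let $\KK$ be the fraction field of $\overline\Lambda$. Put $\overline C:=C\otimes^{\mathsf L}_\Lambda\overline\Lambda$ and $\mathbb W:=E[p]\otimes\overline\Lambda$, and let $\mathbb W'$ be the $\overline\Lambda$-linear Cartier dual of $\mathbb W$.

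No prime splits completely in $\QQ_\infty$, so $H^0(\QQ_\ell,\mathbb W)=0$ for all $\ell$. Hence $H^1(\overline C)$ is a group of classes in $H^1(G_\Sigma,\mathbb W)$ that vanish at all primes of $\Sigma$. Dually, $H^2(\overline C)^*$ embeds in $H^1(G_\Sigma,\mathbb W')$. Choose cocycles $y_1,\dots,y_e$ and $x_0,\dots,x_e$ that give bases over $\KK$ of these two groups.

Let $\cH\subset G_\Sigma$ be the subgroup fixing $\QQ(E[p],\mu_{p^\infty})$. Choose $g_0\in G_\Sigma$ that acts trivially on $E[p]$ and has image $\xi\ne1$ in $\Gal(\QQ_\infty/\QQ)$. It is central modulo $\cH$, and it acts on $\mathbb W$ and $\mathbb W'$ as $\xi$ and $\xi^{-1}$. By Sah's lemma, the restrictions of the $y_i$ to $\cH$ are linearly independent over $\KK$, and so are those of the $x_j$.

Suppose that $E[p]$ is not absolutely irreducible. Then $\QQ(E[p],\mu_{2p})$ is a Galois $p$-extension of an imaginary abelian field, so its cyclotomic $\mu$-invariant is zero \cite{FW,iwasawa}. Each $y_i|_\cH$ is unramified everywhere, and therefore has finite image. This image is stable under $\xi$ and so is zero. Thus $e=0$, which means that $\Pi(\fb)$ generates $\HH^1_{\fP_0}$. Lemma \ref{l:int} now gives $u\in\Lambda_{\fP_0}$. In Steps 2 and 3 we assume that $E[p]$ is absolutely irreducible and that $e>0$.

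\smallskip
\emph{Step 2: tame derivatives.} Let $\mathcal S$ be the set of $g\in G_\Sigma$ that fix $\QQ(\mu_{p^\infty},\Sigma^{1/p})$ and have no non-zero fixed vector on $E[p]$. This set is not empty. For otherwise the subgroup fixing that field would act unipotently on $E[p]$. The image of $G_{\QQ(\mu_p)}$ would then be a normal $p$-subgroup of the Galois image, and hence trivial. The image would thus be abelian, which is not the case.

Each class $y_i\cup x_j\in H^2(G_\Sigma,\overline\Lambda(1))$ vanishes at all finite places, and so is zero. Write $y_i\cup x_j=d\varepsilon_{ij}$. For $g$ with no fixed vector on $E[p]$, define a matrix $\mathbf h(g)$, continuous in $g$, by
\[
\mathbf h(g)_{ij}:=\varepsilon_{ij}(g)-\langle(g-1)^{-1}y_i(g),x_j(g)\rangle.
\]
We claim that the $\mathbf h(g)$ with $g\in\mathcal S$ span the space of all $e\times(e+1)$ matrices over $\KK$.

Suppose that $\sum c_{ij}\mathbf h(g)_{ij}=0$ for all $g\in\mathcal S$. The set $\mathcal S$ is stable under multiplication by the commutator of two elements $\sigma,\sigma'$ of $\cH$. Up to sign, this multiplication changes $\mathbf h(g)_{ij}$ by $\langle y_i(\sigma),x_j(\sigma')\rangle-\langle y_i(\sigma'),x_j(\sigma)\rangle$. So the form $\mathbf c(\sigma,\sigma'):=\sum c_{ij}\langle y_i(\sigma),x_j(\sigma')\rangle$ is symmetric. Replacing $\sigma$ by $g_0\sigma g_0^{-1}$ gives $\xi\mathbf c=\xi^{-1}\mathbf c$, whence $\mathbf c=0$. By absolute irreducibility and linear independence, the vectors $(y_i(\sigma))_i$ span $(\mathbb W\otimes\KK)^e$. The same applies to the $x_j$. Hence every $c_{ij}$ is zero, as claimed.

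Let $q$ be a prime with a Frobenius element $g$ that is close to $\mathcal S$. Let $\psi:G_\QQ\to\FF_p$ be a non-trivial even character of conductor $q$. Then $\psi$ vanishes on the decomposition groups at $\Sigma\cup\{\infty\}$, and $\rgamma(\QQ_q,\mathbb W)=0$. We compute the Bockstein map of $\overline C$ in the direction $\psi$.

Locally at $q$ one has $y_i=db$ with $b=(g-1)^{-1}y_i(g)$. Up to sign, the Bockstein of $y_i$ is the compactly supported class with global component $\psi\cup y_i$, local component $\psi\cup b$ at $q$, and no other local components. Take its product with $x_j$, and remove the global component by means of the coboundary of $\psi\cup\varepsilon_{ij}$. The result is $\pm\mathrm{inv}_q(\psi\cup(\varepsilon_{ij}-b\cup x_j))$. The second factor is an unramified cocycle with value $\mathbf h(g)_{ij}$ at $g$. So the Bockstein map has matrix $\mathbf h(g)$, up to a scalar in $\FF_p^\times$.

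\smallskip
\emph{Step 3: patching.} Choose $g_1,\dots,g_w\in\mathcal S$ for which the $\mathbf h(g_k)$ span, and fix $c$ as in (K4). For each $n$ choose distinct primes $q_{k,n}\nmid c$ that are congruent to $1$ modulo $2p^n$, and whose Frobenius elements tend to $g_k$ as $n\to\infty$. Adjoin to $F$ the real cyclic fields of degree $p^n$ and conductor $q_{k,n}$. This replaces $\Lambda$ by
\[
\Lambda_n:=\Lambda[[X_1,\dots,X_w]]/((1+X_k)^{p^n}-1)_k.
\]
For large $n$ the factors $e_{q_{k,n}}$ are units, so adding these primes to $\Sigma$ does not change $C$. As $E(\QQ)[p]=0$, the complex $C$ is given over $\Lambda$ itself by a minimal matrix $\bA$. The new complex is then given by a lift $\bA_n$ of $\bA$ to $\Lambda_n$. By Lemma \ref{l:int} there is a row vector $z_n$ over $\Lambda_n$ that lifts $(c-\sigma_c)^2z$ and satisfies $z_n\bA_n=0$.

Lift these data to the compact ring $\Lambda[[X_1,\dots,X_w]]$ and pass to a convergent subsequence. We obtain $\bA_\infty$ and $z_\infty$ with $z_\infty\bA_\infty=0$. They specialize at $X=0$ to $\bA$ and $(c-\sigma_c)^2z$.

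Let $\mathcal O'$ be the localization of the power series ring at $(\fP_0,X_1,\dots,X_w)$. Over $\cO'$, the matrix $\bA_\infty$ is equivalent to the sum of an identity matrix and an $(e+1)\times e$ matrix with entries in the maximal ideal. By Step 2, these entries form part of a regular system of parameters of $\cO'/\fP_0\cO'$. The maximal minors of a generic matrix of this size generate an ideal of height two. So the ideal $J$ of maximal minors of $\bA_\infty$ has height two modulo $\fP_0$, and hence has grade at least two in the Cohen--Macaulay ring $\cO'$.

By the Hilbert--Burch theorem, $y\mapsto\det(y\,|\,\bA_\infty)$ identifies the cokernel of $\bA_\infty$ with $J$. Moreover $\Hom(J,\cO')=\cO'$. So $z_\infty$ is an $\cO'$-multiple of this functional. Setting $X=0$ gives $u\in\Lambda_{\fP_0}$.

\smallskip
\emph{Step 4: the other primes.} Let $\fP\ne\fP_0$ have height one. Then $\Lambda_\fP$ is a discrete valuation ring, and $\HH^1_\fP/\Lambda_\fP\Pi(\fb)$ has the same length as $\HH^2_\fP$. If $E$ has potentially good reduction at $p$, then $\HH^2_{\rm loc}$ is finite (see \cite[Th.~12.5(3)]{kato}), and (K3) completes the proof.

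Otherwise, Tate's uniformization shows that $\HH^2_{\rm loc}[1/p]$ is cyclic. It is killed by $x_g:=\chi_{\rm cyc}(g)g-1$ for all $g$ in a subgroup $\mathcal N\subset G_{\QQ_p}$ of index at most two that depends only on $E$. By (K3) and the previous steps, $x_gu\in\Lambda$ for all $g\in\mathcal N$. This holds for every $F$.

Choose $g_1\in\mathcal N$ in inertia, with $\chi_{\rm cyc}(g_1)$ of infinite order. Then $x:=x_{g_1}$ is a non-zero-divisor. Choose $g_2\in\mathcal N$ that fixes $F(\mu_{p^\infty})$ but not the unramified $\ZZ_p$-extension of $\QQ_p$. By Zsigmondy's theorem there are primes $q$ modulo which the order of $p$ is an arbitrarily large power of $p$. Adjoin to $F$ the maximal real $p$-extension of conductor $q$, and call its Galois group $H$. Then $g_2$ has arbitrarily large order $p^k$ in $H$.

Let $u'$ be the analogue of $u$ over $\Lambda[H]$. Both $xu'$ and $(g_2-1)u'$ are integral. The class of $xu'$ in $(\Lambda/x)[H]$ is therefore fixed by $g_2$, and so its image in $\Lambda/x$ is divisible by $p^k$. That image is $xu$, up to a unit. Hence $xu\in\bigcap_k(p^k,x)=(x)$, and $u\in\Lambda$.
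\end{proof}

\section{The proof of Theorem \ref{main}(i) and (ii)}\label{s:proof}

\subsection{Construction of the modular element}
We return to the setting of \S\ref{s:sel}.

\begin{proposition}\label{p:div}
There is an element $\fx$ of $\idet_RD_F$ with $\Delta(\fx)=\theta_{M,t}$.
\end{proposition}

\begin{proof}
Let $\cO$ be the ring of Witt vectors of $\overline\FF_p$. By faithful flatness it suffices to find $\fx$ after extending scalars to $\cO$.

Suppose that a character $\chi$ of $G$ is trivial on the decomposition group of some $\ell\in S_m$. Then $\chi(\theta_{M,t})=0$ by (\ref{e:norm}). Also $\chi\circ\Delta=0$, since $H^2(D_F)\to H^2(Y_\ell)$ has finite cokernel. We consider only the remaining characters. For two functions of $\chi$ we write $\sim$ if they differ by the values of a single unit of $\cO[G]$.

\smallskip
\emph{The analytic side.} Write $\chi=\chi'\chi_p$, where $\chi_p$ has conductor $p^k$ and the conductor of $\chi'$ divides $M':=\prod_{\ell\in S\setminus\{p\}}\ell$. The Gauss sum of $\chi'$ modulo $M'$ is the value at $\chi$ of an element of $\cO[G]$ of augmentation $\pm1$, which is a unit. It follows that
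\[
\fg(\chi)\prod_{\ell\mid M',\ \chi(\ell)\ne0}(-\chi(\ell))\sim\chi'(p)^k\fg(\chi_p).
\]
For $\ell\in S_0\setminus\{p\}$, the unit $1+N_\ell$ takes the value $1$ at characters ramified at $\ell$ and the value $\ell$ at the others. With (\ref{e:norm}), these facts give
\begin{equation}\label{e:an}
\chi(\theta_{M,t})\sim\frac{L_\Sigma(E,\bar\chi,1)}{\Omega}\prod_{\ell\in\Sigma}\gamma_\ell(\chi),
\end{equation}
where $\gamma_\ell(\chi)$ is given by the following table.
\[
\renewcommand{\arraystretch}{2}
\begin{array}{c|cccc}
&\ell\nmid Mt&\ell\mid t&\ell\in S_0&\ell\in S_m\\ \hline
\ell\ne p&\dfrac1{\chi(e_\ell)}&\dfrac{\chi(e_\ell^\#)}{\chi(e_\ell)}&1&\dfrac{1-\bar\chi(\ell)}{1-\bar\chi(\ell)/\ell}\\
\ell=p&\dfrac p{\chi(e_p)}&&p&\chi'(p)^k\fg(\chi_p)\dfrac{1-\chi(p)}{1-\bar\chi(p)/p}
\end{array}
\]

\emph{The primes $\ell\ne p$.} The complex $Y_\ell$ is acyclic at $\chi$, so a basis of $\idet Y_\ell$ has a value at $\chi$. We normalize it so that a square matrix in degrees one and two gives its determinant. We claim that this value is $\sim\gamma_\ell(\chi)$.

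If $\ell\nmid Mt$, then $Y_\ell$ is given in degrees zero and one by ${\rm Fr}_\ell-1$ acting on $T(\mathcal E^0_{\FF_\ell})\otimes R$. This map has determinant $\sim e_\ell$. If $\ell\mid t$, there is in addition the dual complex in degrees one and two, with determinant $\sim e_\ell^\#$. If $\ell\in S_0$, then $Y_\ell=0$.

Let $\ell\in S_m$, and let $\varphi,\iota\in G$ be the images of a Frobenius element and of a generator of tame inertia. Then $Y_\ell$ is an extension of two complexes of length two, namely
\[
R\xrightarrow{1-\varphi^{-1}/\ell}R\quad\text{and}\quad R\xrightarrow{1-\varphi^{-1}(1+\iota+\dots+\iota^{\ell-1})/\ell}R.
\]
The first is in degrees zero and one, and the second is in degrees one and two. The sum $1+\dots+\iota^{\ell-1}$ has value $\ell$ if $\chi$ is unramified at $\ell$, and value $1$ otherwise. This proves the claim.

\smallskip
\emph{The prime $p$.} At $\chi$, the complex $Y_p$ is a line in degree one that is spanned by local points. An element $\fc$ of $\idet Y_p$ therefore gives a vector $c_\chi$ on this line. Put $[y]_\chi:=\sum_\sigma\chi(\sigma)\sigma(y)$. We claim that $[\log_\omega c_\chi]_\chi\sim\gamma_p(\chi)$ for a basis $\fc$.

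If $p\notin S_m$, then $F$ is unramified at $p$, and $\cO_{F,p}$ has an $R$-basis $y$ with $[y]_\chi\sim1$. The logarithm maps $E_2(F_p)$ isomorphically onto $p^2\cO_{F,p}$, and $E_1/E_2\simeq R/p$. The $p$-part of $E_0/E_1$ is isomorphic to $R/e_p$. Indeed, in the good ordinary case it is $R/(\alpha\sigma_p-1)$, with $\alpha$ the unit root. In the additive case it is $R/p$. In the other cases it is zero and $e_p$ is a unit. The claim follows.

Now let $p\in S_m$. Let $K$ run through the unramified $p$-extensions of $\QQ_p$, with Frobenius $\varphi$. Let $\Lambda_2$ be the Iwasawa algebra of $\bigcup_KK(\mu_{p^\infty})$ over $\QQ_p$. It is Cohen--Macaulay of dimension three. Then $Y_p$ is obtained by base change from $\mathbb Y:=\rgamma(\QQ_p,\Lambda_2(1))$. The cohomology of $\mathbb Y$ is the module $\mathbb U$ of norm-compatible principal units in degree one, and $\ZZ_p$ in degree two.

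For a norm-compatible sequence $(u_n)$ in $K(\mu_{p^\infty})$, let $\mathsf f$ be its Coleman series, so that $\mathsf f^{\varphi^{-n}}(\zeta_{p^n}-1)=u_n$. Define a measure $\mu\in\cO_K[[\ZZ_p^\times]]$ by
\[
\int(1+X)^a\,d\mu(a)=\log\mathsf f(X)-p^{-1}\log\mathsf f^\varphi((1+X)^p-1).
\]
The map $(u_n)\mapsto\mu$ has kernel and cokernel $\ZZ_p(1)$ (see \cite{coleman} and \cite[Ch.~I, \S3]{deshalit}). In the limit over $K$ we get a map from $\mathbb U$ to $\mathbb M:=\varprojlim\cO_K[[\ZZ_p^\times]]$, which is free of rank one over $\Lambda_2$.

This map identifies $\mathbb Y$ with $\mathbb M[-1]$ away from the support of $\ZZ_p\oplus\ZZ_p(1)$. That support has codimension two, so the induced isomorphism $\idet\mathbb Y\simeq\mathbb M$ extends over $\Lambda_2$. Our characters lie outside the support, so $c_\chi$ can be computed from the displayed identity.

Put $\langle\mu\rangle_\chi:=\sum_j\chi'(p)^j\int\bar\chi_p\,d\mu^{\varphi^j}$, where $j$ runs modulo $[K:\QQ_p]$. If $k\ge1$, sum the identity against $\chi$ over the primitive $p^k$-th roots of unity. The second term contributes zero, and we find
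\[
[\log u_k]_\chi=\chi'(p)^k\fg(\chi_p)\langle\mu\rangle_\chi.
\]
If $k=0$, let $u_0$ be the norm of $u_1$ to $K$. Then $\log u_0=(1-\varphi^{-1})\log\mathsf f(0)$ and $\int d\mu=(1-\varphi/p)\log\mathsf f(0)$. In both cases $[\log u_k]_\chi=\gamma_p(\chi)\langle\mu\rangle_\chi$. For a basis $\mu$ of $\mathbb M$ one has $\langle\mu\rangle_\chi\sim1$. Since $\omega$ pulls back to a unit multiple of $du/u$, the claim follows.

\smallskip
\emph{Conclusion.} Let $\fz_F$ be the specialization to $F$ of the element in Theorem \ref{t:det}. Using (\ref{e:tri}), let $\fx$ be the product of $\fz_F$, $\fc$ and bases of $\idet Y_\ell$ for $\ell\ne p$. Let $\bA_\chi$ be the specialization at $\chi$ of a matrix for $C$. The factor $\fz_F\otimes\fc$ contributes $\pm\det(\partial c_\chi\,|\,\bA_\chi)$ to $\chi(\Delta(\fx))$, where $\partial$ is the connecting map and the sign does not depend on $\chi$. By the definition of $\Pi$, this determinant is the local Tate pairing of $c_\chi$ with $z$. By (K2) it equals $[\log_\omega c_\chi]_\chi\cdot L_\Sigma(E,\bar\chi,1)/\Omega$. Comparing with (\ref{e:an}), we obtain $\chi(\Delta(\fx))\sim\chi(\theta_{M,t})$, as required.
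\end{proof}

\subsection{A sequence of auxiliary primes}\label{s:aux}
Fix a generator of $\ZZ_p(1)$. Let $g\in G_\QQ$ fix all roots of unity, and suppose that $k:=\det(1-g\mid T)$ is not zero. Choose primes $q_n\to\infty$, with $q_n\equiv1$ modulo $4p^n$, that have Frobenius elements tending to $g$ in $G_\QQ$. Then $q_n\to1$ in $\widehat\ZZ$, and $k_n:=\#E(\FF_{q_n})$ tends to $k$ in $\ZZ_p$.

Let $\psi_n:G_{q_n}\to\ZZ/p^n$ be the power residue symbol at the place that defines the chosen Frobenius element. For every prime $\ell$, the numbers $\psi_n(\ell)$ tend to the value $\psi(\ell)$ at $g$ of the Kummer cocycle of $\ell$.

\begin{lemma}\label{l:aux}
The limit $h(P,Q):=k^{-1}\lim_n\psi_n\langle P,k_nQ\rangle$ exists for $P\in E(\QQ)$ and $Q\in\mathcal E^0(\ZZ)$. One can choose $g$ so that $h$ is non-degenerate on $E(\QQ)\otimes\QQ_p$, and so that $\psi(\ell)\ne0$ for all $\ell\mid N$.
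\end{lemma}

\begin{proof}
Lift $Q$ to $\widetilde Q\in\cW_P(\ZZ)$, and let $\kappa:G_\QQ\to T(W_P)$ be its Kummer cocycle. Then $\langle P,k_nQ\rangle$ is the reduction of $k_n\widetilde Q$, which lies in $\FF_{q_n}^\times$.

Write $\mathsf P_\sigma$ for the characteristic polynomial of $\sigma\in G_\QQ$ on $T$. Then $\mathsf P_\sigma(\sigma)\kappa(\sigma)$ lies in $\ZZ_p(1)$ and is continuous in $\sigma$. If $\sigma$ is the Frobenius element at $q_n$, then $\kappa(\sigma)$ represents $\widetilde Q$ in $\cW_P(\FF_{q_n})\otimes\ZZ_p=T(W_P)/(\sigma-1)$. On this quotient $\mathsf P_\sigma(\sigma)$ acts as $k_n$. Hence the limit exists, and
\[
h(P,Q)=k^{-1}\mathsf P_g(g)\kappa(g).
\]

The representation $V$ is absolutely irreducible. So $G_{\QQ^{\rm ab}}$ does not act unipotently, and some $g$ has $k\ne0$. Let $\cH'$ be the absolute Galois group of $\QQ^{\rm ab}(E[p^\infty])$. The Galois image on $T$ contains a homothety of infinite order. By Sah's lemma, restriction to $\cH'$ is therefore injective on $H^1(\QQ,V)$ and on $H^1(\QQ,\QQ_p(1))$. In particular, after multiplying $g$ by an element of $\cH'$, we have $\psi(\ell)\neq0$ for all $\ell\mid N$.

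Let $P_1,\dots,P_r\in\mathcal E^0(\ZZ)$ be independent, with Kummer cocycles $\kappa_i$. The same injectivity, together with absolute irreducibility, shows that $(\kappa_i)_i:\cH'\to T^r$ has open image. Multiplying $g$ by the commutator of $\sigma,\sigma'\in\cH'$ changes neither $k$ nor any $\psi(\ell)$. It changes $h(P_i,P_j)$ by the value of $\kappa$ on that commutator, which is
\[
\pm\bigl(\langle\kappa_i(\sigma),\kappa_j(\sigma')\rangle_{\rm Weil}-\langle\kappa_i(\sigma'),\kappa_j(\sigma)\rangle_{\rm Weil}\bigr).
\]
A suitable product of $r$ commutators thus adds an invertible diagonal matrix to the matrix of $h$. All but finitely many powers of this product make $h$ non-degenerate.
\end{proof}

We fix such an element $g$. The group ring of $\ZZ/p^n$ over $\ZZ_p$ is $\ZZ_p[[X]]/((1+X)^{p^n}-1)$. The elements $\psi_n(\theta^*_{q_n})$ have bounded denominators. After passing to a subsequence, we may therefore assume that they converge to an element
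\[
\theta_\infty\in\ZZ_p[[X]][1/p].
\]

\subsection{Completion of the proof}
For a $\QQ_p$-valued form on a finitely generated group, write $\disc$ for its determinant on a basis modulo torsion, divided by the square of the torsion order.

Fix $(M,t)$ as in Hypothesis \ref{hyp}, and take $n$ large. Proposition \ref{p:div} gives $\fx_n'$ with $\Delta(\fx_n')=\theta_{Mq_n,t}$. Project this equality to $G$, apply (\ref{e:norm}) and Lemma \ref{l:lead}(ii), and cancel the non-zero-divisor $e_{q_n}$. We obtain $\fx_n\in\idet_RD_F$ with
\[
\Delta(\fx_n)=\theta_{M,t}\quad\text{and}\quad u(\fx_n)=u(\fx_n').
\]
Let $\fx$ be a limit point of the $\fx_n$. Then $\Delta(\fx)=\theta_{M,t}$. By Definition \ref{d:reg} and Lemma \ref{l:lead}(i), claims (i) and (ii) of Theorem \ref{main} follow once we show that $u(\fx)$ is independent of $(M,t)$.

Define a form on $\widetilde A_M\otimes\QQ$ by $h_M(a,b):=k^{-1}\lim\psi_n\langle a,k_nb\rangle$, using the pairing of layer $Mq_n$. Suppose that all Tate parameters of $b$ are units. Each $s_\ell(v_\ell)$ then lies in a compact subgroup, and so is an integral lift. Hence $h_M(a,b)=h(P,Q)$. On the other hand $h_M(a,\sq_\ell)=-\ord_\ell(u_\ell)\,\psi(\ell)$. The limit therefore exists, and the form is block triangular, with
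\[
\disc(h_M)=\disc(h)\prod_{\ell\in S_m}(-\mathrm{Tam}_\ell\,\psi(\ell)).
\]
By (\ref{e:eta}), the elements $\psi_n(\Reg_{Mq_n,t})$ thus converge to $\mathsf e\cdot k\Tam(E)\disc(h)X^{r_M}$, where
\[
\mathsf e:=\prod_{\ell\mid M_0t}\#\mathcal E^0(\FF_\ell)\prod_{\ell\in S_m}(-\psi(\ell))\ne0.
\]
By (\ref{e:norm}), the elements $\psi_n(\theta_{Mq_n,t})$ converge to the product of $\theta_\infty$ and a power series with leading term $\mathsf eX^{\#S_m}$. Now apply Lemma \ref{l:lead}(i) to $\fx_n'$, pass to the limit and cancel. This gives
\begin{equation}\label{e:const}
\theta_\infty\equiv u(\fx)\cdot k\Tam(E)\disc(h)\,X^r\pmod{X^{r+1}}.
\end{equation}
Since $k\disc(h)\ne0$, the number $c_p:=u(\fx)$ does not depend on $(M,t)$. This proves Theorem \ref{main}(i) and (ii).

\section{A tame Gross--Zagier formula and the proof of Theorem \ref{main}(iii)}\label{s:gz}

If $L(E,1)\ne0$, then $r=0$ and $\theta_\infty(0)=kL(E,1)/\Omega$. In this case (\ref{e:const}) gives $c_p=\sha_{\rm an}$.

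From now on we assume that $\ord_{s=1}L(E,s)=1$. Then $r=1$ and $\theta_q^*=-\theta_q$. Write $\hat h$ for the N\'eron--Tate pairing over $\QQ$. By (\ref{e:const}) it suffices to prove the following result.

\begin{theorem}\label{t:gz}
For every non-zero $P\in E(\QQ)\otimes\QQ$ one has
\[
\theta_\infty'(0)=k\cdot\frac{L'(E,1)}{\Omega\,\hat h(P,P)}\cdot h(P,P).
\]
\end{theorem}

\subsection{Heegner points}
By Waldspurger's theorem (see also \cite{BFH}), there is an imaginary quadratic field $K$ in which all primes dividing $2N$ split, and whose character $\epsilon$ satisfies $L(E,\epsilon,1)\ne0$. Let $-\delta$ be its discriminant. Then $\delta$ is odd, square-free and greater than $3$.

Let $\phi:X_0(N)\to E$ be a parametrization with $\phi(\infty)=0$ and $\phi^*\omega=c_0\cdot2\pi if(z)dz$. Let $x$ be a Heegner point over the Hilbert class field of $K$. Write $\fc$ and $\fd$ for the traces to $K$ of $(x)-(\infty)$ and $(x)-(0)$. Both have the same image $P_K$ in $E(K)\otimes\QQ=E(\QQ)\otimes\QQ$. With ${\rm Vol}$ the covolume of the period lattice of $\omega$, the Gross--Zagier formula \cite[Th.~V.2.1]{GZ} reads
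\begin{equation}\label{e:GZ}
L'(E,1)L(E,\epsilon,1)=\frac{4\,{\rm Vol}}{c_0^2\sqrt\delta}\,\hat h(P_K,P_K).
\end{equation}

Call $m$ \emph{good} if it is prime to $N\delta$ and $\sum_{d\mid m}\epsilon(d)=0$. For good $m$ the divisors $\fc$ and $T_m\fd$ are disjoint. There is an integral combination $\mathbf t$ of Hecke operators $T_m$, with $m$ good, that acts on $J_0(N)$ as $\kappa\,\phi^*\phi_*$ for an integer $\kappa\ne0$. To see this, choose an inert prime $\ell$ with $a_\ell\ne0$; one exists since $f\ne f\otimes\epsilon$. By strong multiplicity one, the projector onto $f$ is a rational combination of operators $T_m$ with $m$ prime to $N\delta\ell$. Multiply it by $T_\ell$ and clear denominators.

Below we write $q=q_n$, with $n$ so large that $q\equiv1$ modulo $\delta$ and $q$ is prime to the indices that occur in $\mathbf t$.

For disjoint divisors of degree zero on a curve over a number field $K'$, let $i_v$ be N\'eron's local intersection number. Put
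\[
[\fa,\fb]_{K'}:=\prod_{v\nmid\infty}({\rm N}v)^{i_v(\fa,\fb)}\in\QQ^\times_{>0}\otimes\QQ.
\]
This symbol is symmetric and satisfies the projection formula, and $[{\rm div}\,\varphi,\fb]_{K'}=|{\rm N}\varphi(\fb)|$. On a fixed curve the exponents have bounded denominators. So we may apply $\psi_n$, after clearing denominators, and pass to the limit in $\QQ_p$.

\begin{lemma}\label{l:geom}
Put $\fc_q:=(T_q-q-1)^2\fc$. Then $\lim\psi_n[\fc_q,\mathbf t\fd]_K=-2\kappa k^2h(P_K,P_K)$.
\end{lemma}

\begin{proof}
The prime $q$ splits in $K$. By the Eichler--Shimura relation, at each place above $q$ the divisor $\fc_q$ reduces to the zero divisor, and each of its points reduces into the support of the reduction of $\fc$.

Choose $e\ge1$ so that $e\phi_*\fc$ and $e\phi_*\fd$ both have class $P:=eP_K\in\mathcal E^0(\ZZ)$. Choose a rational divisor $\fa$ of class $P$ that avoids the image of the support of $\fc$. Then $e\,\mathbf t\fd=\kappa\,\phi^*\fa+{\rm div}\,\varphi$ for a function $\varphi$ that does not depend on $q$. For large $q$ one has $\varphi(\fc_q)\equiv1$ modulo $q$. Writing $\fb:=e\,{\rm Tr}_{K/\QQ}\,\phi_*\fc_q$, we deduce that
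\[
e^2\lim\psi_n[\fc_q,\mathbf t\fd]_K=\kappa\lim\psi_n[\fa,\fb]_\QQ,
\]
provided that the second limit exists.

The divisor $\fb$ has class $Q:=2k_n^2P$. Evaluating on $\fb$ a rational section of $W_P\to E$ with divisor $\fa$ gives a rational lift $\widetilde Q$ of $Q$. For large $q$ it lies in the kernel of reduction at $q$, since $\fb$ reduces to zero and avoids $\fa$ modulo $q$. At $\ell\ne q$ one has $\ord_\ell(\widetilde Q/Q_\ell)=i_\ell(\fa,\fb)$, by the description of N\'eron's symbols in \cite[\S2]{MT83}. Hence $\psi_n\langle P,Q\rangle=-\psi_n[\fa,\fb]_\QQ$. The left side tends to $2k^2h(P,P)$, which proves the lemma.
\end{proof}

\subsection{The explicit formula}
Let $m$ be good, and let $a,b,c,d\in\ZZ[1/q]$ satisfy $ad+Nbc=m\delta$. There is at most one unit $y$ modulo $\delta$ with
\[
ya\equiv-b,\qquad yNc\equiv d\pmod\delta.
\]
Put $\sw(a,b,c,d):=\epsilon(y)$ if $y$ exists, and $\sw(a,b,c,d):=0$ otherwise. This weight depends only on residues modulo $\delta$, so powers of $q$ may be dropped from its arguments. Explicitly, $\sw=\epsilon_1(cd)\epsilon_2(-Nab)$, where $\epsilon_2$ and $\epsilon_1$ are the Jacobi symbols modulo $(c,\delta)$ and $\delta/(c,\delta)$.

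Let $\mathcal A$ be an ideal class of $K$. Gross and Zagier show that the finite part of the height pairing of $(x)-(\infty)$ with the $\mathcal A$-conjugate of $T_m((x)-(0))$ is
\[
-\sum_{0<\nu<m\delta/N}r_{\mathcal A}(m\delta-N\nu)\sum_{bc=\nu}\epsilon_1(c)\epsilon_2(-Nb)\,\chi_{\epsilon_1,\epsilon_2}(\mathcal A)\log(b/c)
\]
(see \cite[III.9, IV.4 and V.1]{GZ}). Here $r_{\mathcal A}$ counts the ideals of given norm in $\mathcal A$, and $\chi_{\epsilon_1,\epsilon_2}$ is the genus character. We sum over $\mathcal A$, using $\sum_{\mathcal A}\chi_{\epsilon_1,\epsilon_2}(\mathcal A)r_{\mathcal A}(\nu')=\sum_{ad=\nu'}\epsilon_1(d)\epsilon_2(a)$. This gives
\begin{equation}\label{e:GZfin}
[\fc,T_m\fd]_K=\prod_{ad+Nbc=m\delta}(b/c)^{\sw(a,b,c,d)},
\end{equation}
where $a,b,c,d$ run over positive integers.

Now fix a good $m$ that is prime to $q$. For $\nu\in\ZZ[1/q]$ with $0<N\nu<m\delta$, put $\nu':=m\delta-N\nu$. Define
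\[
\mathfrak s(\nu):=\sum\sw(a,b,c,d)\,\psi_n(b/c),\qquad
o(\nu):=\begin{cases}1&\text{if }\ord_q\nu=-2,\\-2&\text{if }\ord_q\nu\ge0,\\0&\text{otherwise.}\end{cases}
\]
The sum is over positive integers for which $ad$ and $bc$ are the prime-to-$q$ parts of $\nu'$ and $\nu$. The involution $(a,b,c,d)\mapsto(d,c,b,a)$ replaces $y$ by $-1/(Ny)$, and $\epsilon(-N)=-1$. Over the same range, therefore,
\begin{equation}\label{e:zero}
\sum\sw(a,b,c,d)=0.
\end{equation}

\begin{lemma}\label{l:fin}
One has $\psi_n[\fc_q,T_m\fd]_K=\sum_\nu o(\nu)\mathfrak s(\nu)$.
\end{lemma}

\begin{proof}
Modulo $q-1$ one has $(T_q-q-1)^2T_m\equiv T_{mq^2}-4T_{mq}+5T_m$. Put $i:=\ord_q\nu$ and $i':=\ord_q\nu'$. Then either $i=i'<0$ or $\min(i,i')=0$. By (\ref{e:GZfin}) and (\ref{e:zero}), the number $[\fc,T_{mq^j}\fd]_K$ is prime to $q$. Its image under $\psi_n$ is $\sum(i+j+1)(i'+j+1)\mathfrak s(\nu)$, summed over the $\nu$ with $i\ge-j$.

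The coefficient of $\mathfrak s(\nu)$ is thus $1$ if $i=-2$, and $4-4=0$ if $i=-1$. If $i\ge0$ it is
\[
(i+3)(i'+3)-4(i+2)(i'+2)+5(i+1)(i'+1)=2ii'-2=-2.\qedhere
\]
\end{proof}

\subsection{Intersections of modular symbols}
Let $\mathcal Z$ be the quotient of $\ZZ[G_q]$ by its norm element, and let $\chi:G_q\to\mathcal Z^\times$ be the tautological character. The ring $\mathcal Z$ is torsion-free. Since $4p^n$ divides $q-1$, there is a homomorphism
\[
\mathcal Z\to(\ZZ/p^n)[X]/X^2,\qquad\chi(a)\mapsto1+\psi_n(a)X.
\]
Write $\{x\}$ for the vertical path from $x$ to $i\infty$. The chains
\[
Z_1:=\sum_{a\bmod q}\chi(a)\{a/q\},\qquad Z_2:=\sum_{b\bmod q\delta}\chi\epsilon(b)\{b/q\delta\}
\]
are cycles on $X_0(N)$, because all their lower endpoints lie over the cusp $0$ and their weights sum to zero. Intersection numbers are taken for the complex orientation.

\begin{proposition}\label{p:int}
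In $(\ZZ/p^n)[X]/X^2$ one has $Z_1\cdot T_mZ_2=-2X\sum_\nu o(\nu)\mathfrak s(\nu)$.
\end{proposition}

\begin{proof}
\emph{The cusps.} Near $\infty$ each cycle is a weighted sum of rays, of total weight zero. Two such sums, with weights $w_1(x)$ and $w_2(y)$ at the angles $x,y\in\RR/\ZZ$, have local intersection number $\pm\sum w_1(x)w_2(y)B_1(x-y)$. Here $B_1$ is the periodic Bernoulli function.

Now $T_m\{y\}$ is the sum of the paths $\{(ay+j)/d\}$ for $ad=m$ and $j$ modulo $d$. By the distribution relation for $B_1$, the contribution of $\infty$ is
\[
\pm\sum_{ad=m}\sum_{x,y}\chi(qx)\,\chi\epsilon(q\delta y)\,B_1(dx-ay).
\]
A change of variables shows that this is a multiple of $\sum_{a\mid m}\epsilon(a)=0$. The Fricke involution commutes with $T_m$ and multiplies each of the chains $Z_1$ and $Z_2$ by a scalar. So the cusp $0$ contributes nothing either.

\smallskip
\emph{The interior.} Let $\mathcal M_0$ be the ring of integral matrices whose lower left entry is divisible by $N$, and put $\mathsf n(x):=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The remaining contribution is $\sum_\gamma\Phi(\gamma)\,(\{0\}\cdot\gamma\{0\})$. Here $\gamma$ runs over the rational matrices of determinant $m$ modulo $\pm1$, and
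\[
\Phi(\gamma):=\sum_{x,y}\chi(qx)\,\chi\epsilon(q\delta y)\,\mathbf 1_{\mathcal M_0}(\mathsf n(x)\gamma\mathsf n(-y)).
\]
Write $\gamma=\left(\begin{smallmatrix}a&-b/\delta\\Nc&d/\delta\end{smallmatrix}\right)$. Then $\Phi(\gamma)=0$ unless $a,b,c,d\in\ZZ[1/q]$. In that case the Chinese remainder theorem gives $\Phi(\gamma)=\chi(\delta)\,\sw(a,b,c,d)\,\Phi_q(\gamma)$, where
\[
\Phi_q(\gamma):=\sum_{x,y\in\FF_q^\times}\chi(xy)\,\mathbf 1_{M_2(\ZZ_q)}(\mathsf n(x/q)\gamma\mathsf n(-y/q)).
\]

If $b=c=0$ or $a=d=0$, then $\sw=0$, so no two of the geodesics coincide. They cross exactly when $ad$ and $bc$ are both positive. Normalize so that $a,d>0$. The sign of the crossing is then $-{\rm sgn}(c)$. The substitution $(b,c)\mapsto(-b,-c)$ changes the sign of $\Phi$. Hence
\[
Z_1\cdot T_mZ_2=-2\chi(\delta)\sum_{a,b,c,d>0}\sw(a,b,c,d)\,\Phi_q(\gamma).
\]

Let $\alpha$ be a $q$-adic unit. The substitution $(a,d)\mapsto(\alpha a,d/\alpha)$ leaves $\Phi_q$ unchanged, and $(b,c)\mapsto(b/\alpha,\alpha c)$ multiplies it by $\chi(\alpha)^{-2}$. So if we fix $\nu=bc$, $\ord_qa$ and $\ord_qc$, then $\Phi_q$ is a constant multiple of the value of $\chi$ on the prime-to-$q$ part of $b/c$. By (\ref{e:zero}), the sum of these values against $\sw$ is $X\mathfrak s(\nu)$. Modulo $X^2$ we may therefore evaluate the constant, and also $\chi(\delta)$, at the trivial character.

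It remains to show that, for fixed $\nu$ and trivial $\chi$, the sum of $\Phi_q$ over all values of $\ord_qa$ and $\ord_qc$ is $o(\nu)$ modulo $q-1$. Absorb the units $N$ and $\delta$ into the entries of $\gamma$, so that $ad+bc=m$. The matrix that has to be integral is
\[
\begin{pmatrix}a+xc/q&-b+(xd-ya)/q-xyc/q^2\\c&d-yc/q\end{pmatrix}.
\]
With $i$ and $i'$ as in Lemma \ref{l:fin}, there are three cases.
\begin{itemize}
\item Let $\ord_qc=0$. We need $\ord_qa=\ord_qd=-1$, and then there is exactly one pair $(x,y)$. This contributes $1$ when $i=-2$.
\item Let $\ord_qc=1$. We need $a,d\in\ZZ_q$, so that $i\ge0$. We then count the pairs $(\alpha,\beta)$ in $\FF_q$ with $\alpha\beta=m$, $\alpha\ne a$ and $\beta\ne d$. If $i'=0$, the count is $q-3$ for $i=0$ and $q-2$ for $i>0$. If $i'>0$, it is $q-2$ when $a$ or $d$ is a unit, and $q-1$ otherwise. In total this contributes $-2$ when $i=0$ and $-1$ when $i>0$.
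\item Let $\ord_qc\ge2$. We need $a$ and $d$ to be units and $\ord_qb\ge-1$, so that $i>0$. The count is $q-2$ if $\ord_qb=-1$, and $q-1$ otherwise. This contributes $-1$ when $i>0$.
\end{itemize}
The contributions add up to $o(\nu)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:gz}}
By Lemmas \ref{l:geom} and \ref{l:fin} and Proposition \ref{p:int}, one has in $\QQ_p[X]/X^2$
\begin{equation}\label{e:one}
\lim Z_1\cdot\mathbf tZ_2=4\kappa k^2h(P_K,P_K)\,X.
\end{equation}
On the other hand, $Z_1\cdot\mathbf tZ_2=\kappa\,\phi_*Z_1\cdot\phi_*Z_2$. On $E(\CC)$, two cycles with periods $\alpha$ and $\beta$ have intersection number ${\rm Im}(\bar\alpha\beta)/{\rm Vol}$. Since $\chi$ is even, this gives
\[
Z_1\cdot\mathbf tZ_2=\kappa c_0^2\,\chi(\theta_q)\sum_{b\bmod q\delta}\chi\epsilon(b)\,\frac{\Omega\,{\rm Im}\,\lambda(b/q\delta)}{{\rm Vol}}.
\]
The fractions are rational numbers with bounded denominators. The factor $\chi(\theta_q)$ tends to $-\theta_\infty'(0)X$, so only the value of the sum at $X=0$ matters. By Birch's formula and the Hecke relation, that value is $(a_q-2)\,\Omega\sqrt\delta\,L(E,\epsilon,1)/{\rm Vol}$. Moreover $a_q-2$ tends to $-k$. Using (\ref{e:GZ}), we obtain
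\[
\lim Z_1\cdot\mathbf tZ_2=4\kappa k\,\frac{\Omega\,\hat h(P_K,P_K)}{L'(E,1)}\,\theta'_\infty(0)\,X.
\]
As $P_K\ne0$, comparison with (\ref{e:one}) proves Theorem \ref{t:gz}. This completes the proof of Theorem \ref{main}.

\section{The deduction of Corollaries \ref{cor1} and \ref{cor2}}

The two formulas of Corollary \ref{cor1} follow from Theorem \ref{main} on substituting $c_p=\#\sha$. Its last assertion then follows from Remark \ref{r:MT}, applied to every prime $p\nmid\tau$.

In the setting of Corollary \ref{cor2}, the pair $(Mt',t)$ satisfies Hypothesis \ref{hyp}, and $\theta_M^*=\theta_M$. Theorem \ref{main}(i) and (\ref{e:norm}) therefore give
\[
\chi(e_t^\#)\,\chi(e_{t'})\,\chi(\theta_M)\equiv c_p\,\chi(\Reg_{Mt',t})\pmod{\pi^{r_M+1}}.
\]
The orders of $E(\FF_t)$ and $E(\FF_{t'})$ are divisible by $p$, and hence by $\pi^2$. Modulo $\pi^2$ one thus has
\[
\chi(e_t^\#)\equiv-(t-1)(\chi(t)-1),\qquad\chi(e_{t'})\equiv(t'-1)(\chi(t')-1).
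\]
Both elements are uniformizers, and dividing by them proves the corollary.

\begin{example}\label{ex}
Let $E$ be the curve $y^2+y=x^3-x^2$, of conductor $11$. It has $E(\QQ)\simeq\ZZ/5$ and $\sha_{\rm an}=1$. Take $p=5$, $M=11$, $t=2$ and $t'=3$, so that $r_M=1$. Put $\sigma:=\sigma_2$, so that $\sigma_3=\sigma^3$, and put $\pi:=\chi(\sigma)-1$.

Both $A$ and $B$ are generated by $\sq_{11}$, and $j_A=j_B=1$. Since $j(E)=-2^{12}/11$, one has $\langle\sq_{11},\sq_{11}\rangle=\sigma^{-2}$. Corollary \ref{cor2} therefore gives $\pi\chi(\theta_{11})\equiv2$ modulo $\pi$. The valuation of $\chi(\theta_{11})$ is thus exactly $r_M-2=-1$.

This agrees with the known modular symbols of $E$, for which $5\theta_{11}=2\sigma-\sigma^2+\sigma^3-2\sigma^4$. The value of $\chi$ on the right side is $-2\pi^3$ modulo $\pi^4$, and $5\equiv-\pi^4$ modulo $\pi^5$.
\end{example}

\begin{thebibliography}{99}

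\bibitem{BD} M. Bertolini, H. Darmon,
Derived heights and generalized Mazur--Tate regulators,
Duke Math. J. {\bf 76} (1994) 75--111.

\bibitem{BB} D. Bullach, D. Burns,
On Euler systems and Nekov\'a\v r--Selmer complexes,
preprint, arXiv:2509.13894.

\bibitem{BH} D. Bullach, M. H. L. Honnor,
On the refined `Birch--Swinnerton-Dyer type' conjectures of Mazur and Tate,
preprint, arXiv:2511.07203.

\bibitem{BFH} D. Bump, S. Friedberg, J. Hoffstein,
Nonvanishing theorems for $L$-functions of modular forms and their derivatives,
Invent. Math. {\bf 102} (1990) 543--618.

\bibitem{BKS} D. Burns, M. Kurihara, T. Sano,
On derivatives of Kato's Euler system and the Mazur--Tate Conjecture,
arXiv:2103.11535.

\bibitem{BSTW} A. Burungale, C. Skinner, Y. Tian, X. Wan,
Zeta elements for elliptic curves and applications,
preprint, arXiv:2409.01350.

\bibitem{CS} F. Castella, T. Sano,
On the equivariant Heegner point main conjecture and refined conjectures of Birch--Swinnerton-Dyer type,
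preprint, arXiv:2611.34704.

\bibitem{coleman} R. Coleman,
Local units modulo circular units,
Proc. Amer. Math. Soc. {\bf 89} (1983) 1--7.

\bibitem{deshalit} E. de Shalit,
Iwasawa theory of elliptic curves with complex multiplication,
Academic Press, 1987.

\bibitem{FW} B. Ferrero, L. Washington,
The Iwasawa invariant $\mu_p$ vanishes for abelian number fields,
Ann. of Math. {\bf 109} (1979) 377--395.

\bibitem{flach} M. Flach,
Euler characteristics in relative $K$-groups,
Bull. London Math. Soc. {\bf 32} (2000) 272--284.

\bibitem{gross} B. H. Gross,
On the values of abelian $L$-functions at $s=0$,
J. Fac. Sci. Univ. Tokyo {\bf 35} (1988) 177--197.

\bibitem{GZ} B. H. Gross, D. Zagier,
Heegner points and derivatives of $L$-series,
Invent. Math. {\bf 84} (1986) 225--320.

\bibitem{HR} Higher-rank Euler system arguments without big-image hypotheses,
preprint, arXiv:2612.43967.

\bibitem{iwasawa} K. Iwasawa,
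On the $\mu$-invariants of $\ZZ_\ell$-extensions,
in: Number theory, algebraic geometry and commutative algebra, Kinokuniya, 1973, 1--11.

\bibitem{jacquet} H. Jacquet,
Sur un r\'esultat de Waldspurger,
Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986) 185--229.

\bibitem{kato} K. Kato,
$p$-adic Hodge theory and values of zeta functions of modular forms,
Ast\'erisque {\bf 295} (2004) 117--290.

\bibitem{LC} J.-P. Llerena-C\'ordova,
Numerical study of refined conjectures of the BSD type,
preprint, arXiv:2412.17703.

\bibitem{MT83} B. Mazur, J. Tate,
Canonical height pairings via biextensions,
in: Arithmetic and geometry I, Progr. Math. {\bf 35}, Birkh\"auser, 1983, 195--237.

\bibitem{MT} B. Mazur, J. Tate,
Refined conjectures of the `Birch and Swinnerton-Dyer type',
Duke Math. J. {\bf 54} (1987) 711--750.

\bibitem{milne} J. S. Milne,
Arithmetic duality theorems,
Academic Press, 1986.

\bibitem{OAI} OpenAI,
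Exact Birch--Swinnerton-Dyer formula from low Selmer corank,
preprint, October 2026, github.com/openai/math.

\bibitem{ota} K. Ota,
Kato's Euler system and the Mazur--Tate refined conjecture of BSD type,
Amer. J. Math. {\bf 140} (2018) 495--542.

\bibitem{PR} B. Perrin-Riou,
Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques,
Invent. Math. {\bf 89} (1987) 455--510.

\end{thebibliography}
\end{document}
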